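\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\F{{\mathbb F}}
\def\Fb{\overline{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\Ad{{\mathbb A}}
\def\Av{\mathop{\mathbb E}\nolimits}
\def\Fr{\mathrm{Fr}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\Gr{\mathrm{Gr}}
\def\pr{\operatorname{pr}}
\def\tr{\operatorname{tr}}
\def\CC{{\cal C}}
\def\CD{{\cal D}}
\def\CK{{\cal K}}
\def\CR{{\cal R}}
\def\CX{{\cal X}}
\def\CY{{\cal Y}}
\def\bK{{\bf K}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\om{\omega}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\sm{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Real quadratic function fields with nearly maximal regulator}
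\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}
For fixed $q=16^j$ with $j\ge5$ odd, there are infinitely many real quadratic extensions of $\F_q(t)$ with class number $|D|^{o(1)}$ and regulator $|D|^{1/2-o(1)}$, where $D$ is the discriminant.
These exponents are optimal. They are the ones predicted by Gauss's class number one conjecture.
The fields are explicit, and their regulators are bounded below by orders of points on a supersingular elliptic curve.
A degeneration argument and a Ramanujan bound for a unitary group show that most of these points have nearly maximal order.

\tableofcontents

\section*{Introduction}

A quadratic extension $K$ of $\F_q(t)$ is called \emph{real} if the infinite place splits into two places $\infty_\pm$.
Let $h(K)$ be the class number of the integral closure of $\F_q[t]$ in $K$, let $D$ be its discriminant, and put $|D|=q^{\deg D}$.
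The \emph{regulator} $R(K)$ is the order of $\infty_+-\infty_-$ in the Jacobian $J$ of $K$.
For fixed $q$ one has
$$
h(K)R(K)=|J(\F_q)|=|D|^{1/2+o(1)}.
$$
The ideal classes give closed geodesics of length $2R(K)$ in the quotient of the Bruhat-Tits tree by $\GL_2(\F_q[t])$.
The basic problem, here as over $\mathbb Q$, is to separate the two factors.
Gauss's conjecture says that $h=1$ infinitely often.
Its weak form says that for every $\eps>0$ one has $h\le|D|^\eps$, or equivalently $R\ge|D|^{1/2-\eps}$, infinitely often.

Sarnak \cite{Sa} separated the factors on average by ordering discriminants by their regulator.
In \cite{DK}, Deitmar and Kang do this for function fields by means of the zeta function of a non-uniform tree lattice.
Such averages are dominated by the smallest regulators, whereas a typical regulator is expected to be nearly maximal \cite{Ho}.
Lower bounds have remained far from this expectation.
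Over $\mathbb Q$, Yamamoto \cite{Ya} found infinitely many fields with $R\gg(\log D)^3$, and Diao \cite{Di} has shown $R\ge(\log D)^{3/2-o(1)}$ for almost all $D$.
For hyperelliptic curves, the published constructions that we know of, such as \cite{PPW}, give torsion at infinity of order polynomial in the genus, that is, in $\log|D|$.
Class number one is obtained in \cite{Sc} by varying the constant field, and in \cite{LV} by letting the degree of the extension grow.

In this paper we prove the weak form of Gauss's conjecture over a fixed constant field.
Let $j\ge5$ be odd and put
$$
q=16^j,\qquad \delta=\frac{j(j-4)}{2j+1}.
$$
We show in Theorem \ref{main} that for every odd $k\ge3$ there is a real quadratic extension $K$ of $\F_q(t)$ of genus $g=2^k$ with
$$
\log h(K)\ \ll_q\ \frac{g}{(\log g)^{\delta}}.
$$
Since $|D|=q^{2g+2}$, these fields satisfy
$$
h(K)=|D|^{o(1)},\qquad R(K)=|D|^{1/2-o(1)}.
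$$
We do not reach class number one, and the construction uses characteristic two.
Corollary \ref{bounded} shows that the class numbers are even bounded if certain explicit integers do not have too many small prime factors.

The idea is as follows.
Our curves belong to the supersingular family of van der Geer and van der Vlugt \cite{GV}.
As in the Weil descent construction of \cite{GaHS}, we arrange that the Jacobian is essentially the Weil restriction of one elliptic curve over $\F_{q^n}$, where $n=g-1$.
The group $A$ of points of that curve is cyclic.
As the field varies, $\infty_+-\infty_-$ gives a family of points of $A$, and we need one of nearly maximal order.
The family has only $n^{O(1)}$ members, while $|A|\approx q^n$.

We first show that the family generates $A$.
For this we deform the union of a Frobenius graph and its transpose, which is Ihara's idea for supersingular points of modular curves \cite{Ih}.
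Next we show that the Hecke translates of a point of the family are the values of a Radon transform on a finite Grassmannian, so that they satisfy many linear relations.
If a large prime $\ell$ divides the indices of too many points, then expansion and these relations force it to divide all of them, which contradicts generation.
The expansion comes from a Ramanujan bound. We deduce it from the work of L.~Lafforgue, V.~Lafforgue and Genestier by a weight argument in the spirit of \cite{CH}.

\section{Supersingular curves}

Fix an odd $j\ge5$ and put $\rho=2^j$, $r=4^j$, $q=16^j$ and $m=2j$.
Implied constants depend only on $j$.
Let $\Fb$ be an algebraic closure of $\F_2$ and let $\om\in\F_4\sm\F_2$.
We write $\Fr$ for the squaring map and
$$
\tau=\Fr^2,\qquad \phi=\tau^j,\qquad T=\tau^{m},\qquad \sigma=\om T.
$$
On a plane curve, the Frobenius maps act on both coordinates, and $\om$ multiplies the first coordinate only.
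Cohomology of curves is taken with coefficients in $\mathbb Q_3$.

Let $E$ be the supersingular elliptic curve $y^2+y=x^3$.
On $E$ one has $\tau=-2$, so $\phi=-\rho$ and $\sigma=r\om$.
Let $k\ge3$ be odd and $n=2^k-1$, so that $n\equiv1\bmod3$.
The group
$$
A=\ker(\sigma^n-1)=\ker(r^n\om-1)\subset E(\Fb)
$$
has odd order $M=r^{2n}+r^n+1$.
It is cyclic, because $r^n\om-1$ is divisible by no rational prime in $\Z[\om]$.

Choose a primitive polynomial $P$ of degree $k$ over $\F_2$. It stays irreducible over $\F_4$. Put
$$
W=\{a\in\Fb: P(\sigma)a=0\},\qquad W^\times=W\sm\{0\}.
$$
Then $W$ has dimension $m$ over the field $\F_4[\sigma]/(P)$.

\begin{definition}
A finite $\F_4[\sigma]$-submodule of $\Fb$ is called \emph{isotropic} if the $\F_4$-linear map $\sigma$ has odd order on it, and $\la^2\la'\ne1$ for any two of its eigenvalues $\la,\la'$.
\end{definition}

An isotropic module meets $\F_4$ in $0$.
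The module $W$ is isotropic, since $n$ divides no number $2^c+1$.

\begin{lemma}\label{iso}
Let $I$ be isotropic and let $\nu$ be odd with $\sigma^\nu=1$ on $I$.
Every bi-additive $\Fb$-valued pairing between submodules of $I$ which is invariant under $\om$ and $\sigma$ vanishes.
For $b\in I$ there is a unique point $[b]=(b,y(b))\in E$ with $\sum_{i<\nu}y(b)^{q^i}=0$.
It does not depend on $\nu$, and $b\mapsto[b]$ commutes with $\om$ and $\sigma$.
\end{lemma}

\begin{proof}
On $I\otimes_{\F_2}\Fb$ the pair $(\om,\sigma)$ is diagonalizable, with joint eigenvalues $(\om,\la)$ and $(\om^2,\la^2)$.
No product of two of these is $(1,1)$, which gives the first claim.
Applying it to $\sum_{i<\nu}(\sigma^ib)^2\sigma^ib'$ we get $\sum_{i<\nu}(\sigma^ib)^3=0$.
So if $y^2+y=b^3$, the sum $\sum_{i<\nu}y^{q^i}$ lies in $\F_2$, and in particular $y^{q^\nu}=y$.
Replacing $y$ by $y+1$ changes the sum by $1$. The claims follow.
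\end{proof}

Note that $[a]\in A$ for $a\in W$.

The \emph{adjoint} of an additive polynomial $u=\sum c_i\Fr^i$ is $u^*=\sum\Fr^{-i}c_i$. One has $(uv)^*=v^*u^*$.
For polynomials over $\Fb$ we write $f\equiv f'$ if $f+f'=h^2+h$ for some polynomial $h$.
An additive polynomial $u$ satisfies $u\equiv u^*(1)z$. So $u\equiv0$ if and only if $u^*(1)=0$, and then there is a unique additive choice of $h$.
Put $e=\Fr+\Fr^{-1}$, which has kernel $\F_4$.
For additive $L$ and $v\in\Fb$ we have
\begin{equation}\label{polar}
v^2L(z)+vL(z)^2\ \equiv\ L^*(ev)\,z.
\end{equation}

Let $U$ be a $\sigma$-stable subgroup of an isotropic module, of order $2^l$.
Put $u(z)=\prod_{b\in eU}(z+b)$ and $L=u^*\Fr^l$.
Then $L$ is a separable additive polynomial of degree $2^l$ with $L^*(eU)=0$. Let $C_U$ be the smooth projective curve
$$
y^2+y=L(z)^3.
$$
By \eqref{polar}, for $v\in U$ there is a unique additive $B_v$ with $B_v^2+B_v=v^2L+vL^2$, the squares being taken pointwise.
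We get morphisms of degree $|U|$,
$$
f_v:C_U\to E,\qquad f_v(z,y)=\big(L(z)+v,\ y+B_v(z)+y(v)\big).
$$

\begin{lemma}\label{curve}
\begin{enumerate}
\item[\rm(a)] $L$ commutes with $\sigma$, and $f_{\sigma v}\sigma=\sigma f_v$. If $\om U=U$, the same holds for $\om$.
\item[\rm(b)] The pairing $U\times\ker L\to\F_2$, $(v,c)\mapsto B_v(c)$, is perfect.
\item[\rm(c)] $C_U$ has genus $|U|$, and $H^1(C_U)$ is the orthogonal direct sum of the spaces $f_v^*H^1(E)$, $v\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The group $eU$ is stable under $\om^2T$, so $u\om^2T=\om^{2^{l+1}}Tu$.
Taking adjoints gives $u^*\om^{2^l}T=\sigma u^*$, that is, $L\sigma=\sigma L$.
If $\om U=U$, then $u$ is $\F_4$-linear and $l$ is even, so $L\om=\om L$.
The claims on $f_v$ follow from the uniqueness of $B_v$.

(b) If $B_v$ vanishes on $\ker L$, it factors through $L$. Then $v^2x+vx^2\equiv0$, so $v\in U\cap\F_4=0$. Both groups have order $2^l$.

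(c) $L^3$ is equivalent to a polynomial of degree $2^{l+1}+1$, so the genus is $2^l$.
Translation of $z$ by $c\in\ker L$ multiplies $f_v$ by $(-1)^{B_v(c)}$.
By (b), the spaces $f_v^*H^1(E)$ belong to distinct quadratic characters of $\ker L$. Hence they are independent and orthogonal, and their dimensions add up to $2|U|$.
\end{proof}

\begin{proposition}\label{field}
For every $a\in W^\times$ there is a real quadratic extension $K_a$ of $\F_q(t)$ of genus $g=2^k$ and discriminant $t^{2g+2}$ with
$$
h(K_a)R(K_a)=(q+r+1)M,\qquad h(K_a)\le(q+r+1)\,|A/\langle[a]\rangle|.
$$
\end{proposition}

\begin{proof}
Take $U=\F_2[\sigma]a$. It has order $2^k$, and $\sigma$ is transitive on $U\sm\{0\}$.
Choose $\beta\ne0$ with $\sigma\beta=\beta$.
By Lemma \ref{curve}(a), $L(\beta z)^3$ has coefficients in $\F_q$.
Let $K_a$ be given by
$$
y^2+y=L(\beta/t)^3.
$$
This is an $\F_q$-form of $C_U$ whose Frobenius endomorphism is $\sigma$.
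It ramifies only at $t=0$, and $t=\infty$ splits into the points $(z,y)=(0,0)$ and $(0,1)$.
By Lemma \ref{curve}, the $f_v$ give an isogeny $J\to E^U$ which turns Frobenius into $(b_v)\mapsto(\sigma b_{\sigma^{-1}v})$.
Therefore $|J(\F_q)|=\deg(\sigma-1)\deg(\sigma^n-1)=(q+r+1)M$.
Finally, $f_a$ maps $\infty_+-\infty_-$ to $\pm2[a]$, so the order of $[a]$ divides $R(K_a)$.
\end{proof}

We shall use the following lemma twice.

\begin{lemma}\label{quot}
Let $C$ be a curve $y^2+y=f(z)$ with $f\in\Fb[z^3]$.
Let $\Gamma$ be a group of automorphisms $(z,y)\mapsto(z+v,y+b(z))$ of $C$, with $b$ polynomial, which is normalized by $\om$ and projects isomorphically onto a finite $\F_4$-space $U$ of translations.
If $C/\Gamma$ has genus one, then there is a quotient map
$$
\pr:C\to E,\qquad \pr(z,y)=(L'(z),y+h(z)),\qquad L'(z)=c\prod_{v\in U}(z+v),
$$
which commutes with $\om$. Here $c\ne0$ and $h$ is a polynomial.
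\end{lemma}

\begin{proof}
Put $u=\prod_{v\in U}(z+v)$.
As $\Fb[z]$ is \'etale and Galois over $\Fb[u]$, the cocycle $b$ is a coboundary.
So some $y'=y+h(z)$ is $\Gamma$-invariant, and $y'^2+y'$ is a polynomial in $u$.
The genus is one, so after changing $h$ this polynomial is $\gamma u^3+\gamma'u$ with $\gamma\neq0$.
Since $\om$ descends to $C/\Gamma$ and multiplies $u$ by $\om$, we have $\gamma'=0$.
Now rescale $u$.
The only automorphism of $E$ of order three which multiplies $x$ by $\om$ is $\om$ itself.
\end{proof}

\section{A generation theorem}

\begin{theorem}\label{gen}
The points $[a]$, $a\in W$, generate $A$.
\end{theorem}

The proof uses a family of correspondences on the Hermitian curve
$$
H:\quad y^\rho+y=x^{\rho+1}.
$$
Note that $3\mid\rho+1$, so $\om$ acts on $H$.

\begin{lemma}\label{psi}
There is a morphism $\psi:H\to E$ of $2$-power degree which commutes with $\om$ and $\phi$, and whose first coordinate is an additive polynomial in $x$.
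\end{lemma}

\begin{proof}
Put $\tr y=y+y^2+\dots+y^{\rho/2}$.
Then $(x,\tr y)$ maps $H$ onto the curve $C:y^2+y=x^{\rho+1}$, which has $\dim H^1(C)=\rho$.
Translation by $v\in\F_r$ has two lifts $(x+v,y+\tr(v^\rho x)+\mathrm{const})$ to $C$.
The square of such a lift adds $\tr(v^{\rho+1})$ to $y$, and the commutator of lifts of $v,v'$ adds $\operatorname{Tr}_{\F_r/\F_2}(v^\rho v')$.
So a lift of $v\ne0$ is conjugate to its product with the hyperelliptic involution. Hence it has trace zero on $H^1(C)$.

Now $\tr(v^{\rho+1})=\operatorname{Tr}_{\F_r/\F_4}(v^{\rho+1})$ is a Hermitian form on the $j$-dimensional $\F_4$-space $\F_r$.
It vanishes on a subspace of dimension $(j-1)/2$, which has $\rho/2$ elements.
The lifts of this subspace form an elementary abelian $2$-group.
In it, the hyperelliptic involution has an $\om$-stable complement $\Gamma$.
By the trace computation, $H^1(C)^\Gamma$ has dimension two, and Lemma \ref{quot} gives $\psi$.
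As $H$ is maximal over $\F_r$, the map $\phi$ acts as $-\rho$ on its Jacobian, as it does on $E$.
Since $\psi(\infty)=0$, it follows that $\psi\phi=\phi\psi$.
\end{proof}

For $s\ne1$ let $G_s$ be the set of pairs of affine points $(x,y),(x',y')$ of $H$ with
\begin{equation}\label{corr}
(x+sx')^r=(1+s)^{r-\rho}(s^\rho x+x'),\qquad
y+y'=\left(\frac{x+sx'}{1+s}\right)^\rho(x+x').
\end{equation}
If the first equation holds, the right hand side $w$ of the second satisfies
$$
w^\rho+w=\frac{(x+x')^\rho(s^\rho x+x')+(x+x')(x^\rho+s^\rho x'^\rho)}{1+s^\rho}=x^{\rho+1}+x'^{\rho+1}.
$$
So if one point of a solution of \eqref{corr} lies on $H$, then so does the other.
One checks that $G_0$ is the graph of $\phi$, that $G_{1/s}$ is the transpose of $G_s$, and that $G_s$ is stable under $(\om,\om)$.

Let $S$ be the shift $(Sx)_i=x_{i+1}$ on sequences indexed by $\Z/n$, and let $\CC$ be the $k$-dimensional linear space $P(S)x=0$.
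It is stable under applying an additive polynomial to all coordinates.
As no two roots of $P$ have product one, we have $\sum_ix_ix_i'=0$ for $x,x'\in\CC$.

\begin{definition}
A \emph{chain} consists of parameters $s,s'\ne1$ and affine points $p_i=(x_i,y_i)$ and $p_i'=(x_i',y_i')$ of $H$, for $i\in\Z/n$, such that $x,x'\in\CC$ and
$$
(p_i,p_i')\in G_s,\qquad (p_i',\om^{-1}p_{i+1})\in G_{s'}.
$$
We put $\theta=ss'$ and write $\CY$ for the variety of chains with $P(\om\theta^\rho)\ne0$.
\end{definition}

\begin{lemma}\label{etale}
$\CY$ is \'etale over the $(s,s')$-plane.
\end{lemma}

\begin{proof}
The equations for $x,x'$ are given by a map $\CC^2\to\CC^2$.
Up to non-zero factors, its derivative is $(x,x')\mapsto(s^\rho x+x',\ s'^\rho x'+\om^{-1}Sx)$.
This is invertible when $\om\theta^\rho$ is not a root of $P$.
Given $x,x'$, choose a root $y_0$ of the separable equation $y^\rho+y=x_0^{\rho+1}$.
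Then \eqref{corr} determines $y_0',y_1,\dots$ in turn.
The total increment after one round is a sum of two scalar products of elements of $\CC$. So it vanishes, and the chain closes up.
\end{proof}

\begin{lemma}\label{val}
For a chain over a non-archimedean field with $0<|\theta|<1$, either all or none of the $x_i,x_i'$ are integral.
\end{lemma}

\begin{proof}
Write the first equation of \eqref{corr} as
$$
x^r+us^\rho x=s^rx'^r+ux',\qquad u=(1+s)^{r-\rho}.
$$
If $|s|\le1$ and $x'$ is integral, then $x$ is integral.
This settles the case $|s|,|s'|\le1$.
By transposition, if $|s|\ge1$ and $x$ is integral, then $x'$ is integral.

If $0<|s|<1$, then $|u|=1$. With $b=|s|^{-1/(r-1)}$, comparing the terms shows:
\begin{enumerate}
\item[(i)] if $|x|\le1$, then $|x'|\le1$ or $|x'|=b^r$;
\item[(ii)] $|x|>b$ if and only if $|x'|>b^r$, and in this case $|x'|=|x|/|s|$.
\end{enumerate}
By symmetry we may assume $|s|<1<|s'|$. Then $b'=|s'|^{1/(r-1)}<b$.
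Suppose $|x_i'|\ge b^r$ for some $i$.
Applying (ii) to $G_{1/s'}$ gives $|x_{i+1}|=|x_i'|/|s'|>b^r|s|=b$.
Applying (ii) to $G_s$ then gives $|x'_{i+1}|=|x_i'|/|\theta|>|x_i'|$.
Iterating contradicts periodicity.
So the second alternative in (i) never occurs, and integrality propagates forward around the chain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
Suppose that all $[a]$ lie in $\ell A$ for some prime $\ell\mid M$.
The \'etale isogeny
$$
\Lambda:E^n\to E^n,\qquad \Lambda(b)_i=\sigma b_i-b_{i+1},
$$
has kernel isomorphic to $A$, via $b\mapsto b_0$.
It induces a cyclic \'etale cover $E^n/\ell A\to E^n$ of degree $\ell$.
For a chain put $b_i=\psi(p_i)$ and $b_i'=\psi(p'_i)$, and define a map $c:\CY\to E^n$ by
$$
c_i=\sigma b_i-\om\phi b_i'.
$$
We pull the cover back along $c$ and compare the fibres $\theta=1$ and $\theta=0$.

\emph{The fibre $\theta=1$.}
Let $\eps\in\CC$ be a non-zero sequence with entries in $\{0,1\}$, and let $o=(0,0)\in H$.
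Let $Y$ be the curve of pairs $(p,s)$ with $p=(x,y)\in H$, $x\ne0$ and $s^\rho=y^{\rho-1}$.
It is purely inseparable over an open part of $H$.
On $Y$ we have $s\ne0,1$ and $(1+s)^\rho=x^{\rho+1}/y$, which gives $(p,o)\in G_s$.
So we get a chain by putting $s'=1/s$, $p_i'=o$, and $p_i=p$ or $o$ according as $\eps_i=1$ or $0$.
As $P(\om)\ne0$, this defines a map $Y\to\CY$.
Up to a translation, $c|_Y$ is the composite of $\sigma\psi$ with the map $\iota:E\to E^n$, $\iota(b)=(\eps_ib)_i$.

We claim that the cover is non-trivial over $Y$.
On Tate modules it is given by a non-zero homomorphism $(t_i)\mapsto\sum_i\chi_i(t_i)\in\Z/\ell$ which vanishes on the image of $\Lambda$.
This means $\chi_i\sigma=\chi_{i-1}$.
As $A$ is cyclic, it follows that $\chi_i=\zeta^i\chi_0$ for some $\zeta\in\Z/\ell$ with $\zeta^n=1$.
The pullback along $\iota$ is given by $d(\zeta)\chi_0$, where $d(\zeta)=\sum_i\eps_i\zeta^i$.
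Every non-zero binary sequence in $\CC$ has $2^{k-1}$ entries equal to one.
Hence $\eps$ shares $2^{k-2}$ ones with each of its non-trivial shifts. This gives
$$
d(1)=2^{k-1},\qquad d(\zeta)d(\zeta^{-1})=2^{k-2}\quad\text{for }\zeta\ne1.
$$
So $d(\zeta)\ne0$. The degree of $Y\to E$ is a power of two, and the claim follows.

\emph{The fibre $\theta=0$.}
Let $X$ be a normal projective compactification of the component of $\CY$ which contains the image of $Y$, chosen so that $\theta$ and all $p_i,p_i'$ extend to morphisms on $X$.
Every closed point of the fibre $X_0=\theta^{-1}(0)$ is the reduction of a chain over $\Fb((\varpi))$ with $0<|\theta|<1$.
By Lemma \ref{val} there are two cases.
Either all $b_i,b_i'$ reduce to $0$, or the chain is integral.
In the latter case $|s|<1$ or $|s'|<1$, so one of the two correspondences reduces to $\phi$.
Therefore $X_0$ is the union of the closed subsets
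$$
X_1=\{b_i'=\phi b_i\text{ for all }i\},\qquad X_2=\{b_{i+1}=\om\phi b_i'\text{ for all }i\}.
$$
On $X_1$ we have $c=0$, and on $X_2$ we have $c=\Lambda(b)$.
So $0$ and $b$ define sections of the cover over $X_1$ and $X_2$ respectively.
At a point of $X_1\cap X_2$ we have $b_i=\sigma^ib_0$.
Either $b=0$, or the first coordinates of the $b_i$ form a sequence in $\CC$, and then $b_0=\pm[a]$ with $a\in W$.
In both cases $b_0\in\ell A$.
The sections therefore agree on $X_1\cap X_2$, and the cover is trivial over $X_0$.

\emph{Comparison.}
Let $X\to\Theta\to\mathbb P^1$ be the Stein factorization of $\theta$.
By proper base change, the cover is trivial over the henselization of $\Theta$ at a point above $0$.
So it becomes trivial over a separable closure of $\Fb(\Theta)$.
Since $\Fb(\Theta)$ is algebraically closed in $\Fb(X)$, the cover is generically given by $w^{1/\ell}$ for some $w\in\Fb(\Theta)^\times$.
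By Lemma \ref{etale}, $\theta-1$ vanishes to order one along the image of $Y$.
So the order of $w$ along this curve equals its order at the point of $\Theta$ below it.
This order is divisible by $\ell$, because the cover is \'etale.
We may therefore take $w$ to be a unit at that point.
Then $w$ is a non-zero constant on $Y$, and the cover is trivial over $Y$. This is a contradiction.
\end{proof}

\section{Hecke relations}

Let $N=4^d\ge16$, let $Q$ be a primitive polynomial of degree $d$ over $\F_4$, and put $V=\ker Q(\sigma)$.
This is an $m$-dimensional space over $\F_N=\F_4[\sigma]/(Q)$.
The roots of $Q$ have order $N-1\ne n$, and $N-1>2+4^i$ for $i<d$.
So $W\oplus V$ is isotropic.
Let $Q^\dagger$ be the polynomial whose roots are the $\la^{-2}$ with $Q(\la)=0$. It is prime to $PQ$.
Let $\Gr$ be the set of $j$-dimensional $\F_N$-subspaces of $V$.

The skew Laurent polynomial ring $\CR=\F_q[\tau,\tau^{-1}]$ acts on $W$ and $V$.
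It is an Azumaya algebra of degree $m$ over $\F_4[T,T^{-1}]$.
Its skew field of fractions $\CD$ has centre $\CK=\F_4(T)$, and it remains a division algebra at $T=0$, with uniformizer $\tau$.

\begin{proposition}\label{hecke}
For each $U\in\Gr$ there is an element $g_U=L'L^{-1}$ of $\CD$ with the following properties.
\begin{enumerate}
\item[\rm(a)] $L$ divides $Q^\dagger(\sigma)$ and $L'$ divides $Q(\sigma)$ in $\CR$. So $g_U$ acts bijectively on $W$ and acts on $V$. Its kernel on $V$ is $U$.
\item[\rm(b)] $g_U^*eg_U=e$.
\item[\rm(c)] For $a\in W$, the points $[g_Ua]$ and $\sum_{v\in U}[a+v]$ have the same order.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L$ be the polynomial defining $C_U$.
It commutes with $\om$ and $\sigma$, so it lies in $\CR$.
The pairing of Lemma \ref{curve}(b) is invariant under $\om$ and $\sigma$.
Comparing eigenvalues shows that $Q^\dagger(\sigma)$ kills $\ker L$.
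So $L$ divides $Q^\dagger(\sigma)$, and it is bijective on $W\oplus V$.
Put $U_1=V\cap L^{-1}(U)$.
For $v_1\in U_1$ and $v=Lv_1$, the map
$$
\gamma_v(z,y)=(z+v_1,\ y+B_v(z)+y(v))
$$
is an automorphism of $C_U$, and $f_0\gamma_v=f_v$.
For $z\in W\oplus V$ we have
\begin{equation}\label{y}
y(Lz+v)=y(Lz)+B_v(z)+y(v).
\end{equation}
Indeed, both sides solve the same Artin-Schreier equation, and the pairing $\sum_{i<\nu}B_v(z)^{q^i}=\sum_{i<\nu}B_{\sigma^iv}(\sigma^iz)$ vanishes by Lemma \ref{iso}.
Thus $\gamma_v$ permutes the points $(z,y(Lz))$ by translating $z$.
A lift of a translation is determined by its effect on one affine point.
So the $\gamma_v$ form a group $\Gamma\cong U_1$, which is normalized by $\om$.
This group permutes the summands in Lemma \ref{curve}(c) simply transitively, so $C_U/\Gamma$ has genus one.
Let $\pr$ and $L'$ be given by Lemma \ref{quot}.

The morphism $\Phi=\sum_{v\in U}f_v$ is $\Gamma$-invariant, so $\Phi=\alpha\circ\pr$ for an endomorphism $\alpha$ of $E$.
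By orthogonality $\deg\Phi=|U|^2$.
Hence $\deg\alpha=|U|$ is a power of two, and $\alpha$ is bijective on $E(\Fb)$.
As $\Phi$ and $\pr$ commute with $\om$, so does $\alpha$. Therefore $\alpha$ commutes with $\sigma=r\om$.
As $\Phi$ commutes with $\sigma$, so does $\pr$.
It follows that $L'\in\CR$. Its kernel is $U_1$, and (a) follows.

We have $L^3\equiv L'^3$.
Translate $z$ by any $c\in\Fb$ and subtract. Then \eqref{polar} gives $L^*eLc=L'^*eL'c$, which proves (b).

Finally, let $z\in W$ with $Lz=a$, and evaluate $\Phi=\alpha\circ\pr$ at $(z,y(a))$.
By \eqref{y} we get $\sum_{v\in U}[a+v]=\pm\alpha[g_Ua]$, which proves (c).
\end{proof}

\section{A Ramanujan bound}

The formula $g^\dagger=e^{-1}g^*e$ defines an involution of $\CD$ with $\om^\dagger=\om^2$ and $\sigma^\dagger=\sigma^{-1}$.
Let $\CK_0\subset\CK$ be its fixed field, with adele ring $\Ad$.
Let $G$ be the unitary group $g^\dagger g=1$. It is a connected anisotropic reductive group over $\CK_0$, and $g_U\in G(\CK_0)$.

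Let $v_0,\fp,\fq$ be the places of $\CK_0$ below $T=0$, $P(\sigma)=0$ and $Q(\sigma)=0$.
All three split in $\CK$, the last two by isotropy.
So at these places the local group $G_v$ is the multiplicative group of the corresponding completion of $\CD$.
For $v\ne v_0$ let $\bK_v$ be the group of elements of $G_v$ which are units in the completion of $\CR$.
Since $e=\Fr^{-1}(1+\tau)$, the involution preserves $\CR$ away from $T=1$.
Hence $\bK_\fp$ and $\bK_\fq$ are maximal compact subgroups of groups $\GL_m$, and they map onto $\GL(W)$ and $\GL(V)$.

Fix an isomorphism $\overline{\mathbb Q}_3\cong\mathbb C$.
The \emph{weight} of a Frobenius eigenvalue $\alpha$, at a place with residue field of order $q_v$, is $2\log|\alpha|/\log q_v$.
A \emph{string} of length $l$ and centre $w$ is a set $\{w+l-1,w+l-3,\dots,w-l+1\}$.
We use the following known results.
\begin{enumerate}
\item[(A)] A cuspidal automorphic representation $\pi$ of $G$ has a semisimple global Langlands parameter which matches the Satake parameters at the unramified places \cite[\S12]{VL}. At every place $v$, the semisimplified restriction of the parameter depends only on $\pi_v$ \cite[Th\'eor\`eme 0.1]{GL}. See \cite[\S2]{GHS} for these statements for general reductive groups.
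\item[(B)] An irreducible lisse $\overline{\mathbb Q}_3$-sheaf on a curve over a finite field is pure of some real weight $w$ \cite[Th\'eor\`eme VII.6]{LL}. At any place, its Frobenius weights form a union of strings with centre $w$ \cite[1.8.4]{De}.
\item[(C)] An irreducible unramified unitary representation of $\GL_m$ over a local field is parabolically induced from characters of blocks $\GL_{l_i}$. The weights of its Satake parameter form strings of lengths $l_i$ with centres in the open interval $(-1,1)$ \cite{Ta}.
\end{enumerate}

\begin{lemma}\label{temp}
Let $\pi$ be an irreducible constituent of $L^2(G(\CK_0)\backslash G(\Ad))$ with $\pi_{v_0}$ trivial and $\pi_\fq$ unramified.
Then $\pi_\fq$ is tempered or one-dimensional.
\end{lemma}

\begin{proof}
As $G$ is anisotropic, both $\pi$ and the trivial representation are cuspidal.
Restricting the parameter of $\pi$ to $\CK$ gives an $m$-dimensional Galois representation.
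By (A), its weights at $T=0$ are the same as for the trivial representation.
By Chebotarev's theorem, the latter are $m-1,m-3,\dots,1-m$.

Let the irreducible summands have dimensions $m_i$ and weights $w_1\ge w_2\ge\dots$.
The weights at $T=0$ are distinct and congruent modulo $2$.
So by (B), each summand contributes a single string there, and these strings are consecutive.
If there is only one summand, then $w_1=0$ and $\pi_\fq$ is tempered.
Otherwise
$$
w_1=m-m_1\ge1,\qquad w_1-w_2=m_1+m_2.
$$
The weights at $\fq$ are the $w_i$.
Since $w_1\ge1$, it is the top of a string of length at least two in (C).
So $w_2\ge w_1-2$. This forces $m_1=1$ and $w_1=m-1$.
That string therefore has length $m$, and $\pi_\fq$ is a character.
\end{proof}

We write $\Av$ for the average over a finite set or a compact group.

\begin{proposition}\label{mix}
Let $f:W^\times\to\mathbb R$ have mean zero and be invariant under $\om$ and $\tau$.
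Let $\eta$ be a $\GL(V)$-invariant function on $\Gr\times\Gr$ with $|\eta|\le1$. Then
$$
\big|\Av_{U,U'}\,\eta(U,U')\,\Av_af(g_Ua)f(g_{U'}a)\big|\ \le\ qN^{-j^2}\,\Av_af(a)^2.
$$
\end{proposition}

\begin{proof}
Put $\bK^+=G_{v_0}\times\prod_{v\ne v_0}\bK_v$ and let $\bK$ be its maximal compact subgroup.
These groups act on $W$ through $\bK_\fp$.
The group $G(\CK_0)\cap\bK^+$ consists of the unitary units of $\CR$, so it is generated by $\om$ and $\tau$.
Fix $a_0\in W^\times$.
We can therefore define a function $F$ on $G(\CK_0)\backslash G(\Ad)$ by
$$
F(\gamma x)=f(xa_0)\qquad(\gamma\in G(\CK_0),\ x\in\bK^+),
$$
and $F=0$ outside the image $\CX$ of $\bK^+$.
Since $\bK^+=\tau^\Z\bK$, the set $\CX$ is one $\bK$-orbit. We give it volume one, so that $\|F\|^2=\Av f^2$.

The function $F$ is fixed by $G_{v_0}$ and $\bK_\fq$.
If $\pi_\fq$ is one-dimensional, then by strong approximation \cite{Pr} the forms in $\pi$ are invariant under the adelic points of the derived group of $G$.
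They are then orthogonal to $F$, because $\SL(W)$ is transitive on $W^\times$.
By Lemma \ref{temp}, $F$ generates a tempered representation of $G_\fq$. So
$$
|\langle gF,F\rangle|\le\Xi(g)\|F\|^2\qquad(g\in G_\fq),
$$
where $\Xi$ is Harish-Chandra's spherical function.

Let $h_U$ be the element $g_U^{-1}$, placed at $\fq$ only.
By Proposition \ref{hecke}(a), $g_U$ lies in $\bK_v$ for $v\ne v_0,\fq$.
At $\fq$ its elementary divisors are $1$ and $Q$, each $j$ times, and the coset $\bK_\fq g_U$ is determined by the kernel $U$.
So if $x\in\bK$ has $\fq$-component $\kappa$, then $g_{\kappa U}\,x\,h_U\in\bK^+$.
It follows that $\CX h_U\subset\CX$, with equality since the volumes agree, and that $F(xh_U)=f(g_{\kappa U}xa_0)$.
Thus
$$
\Av_\kappa\Av_af(g_{\kappa U}a)f(g_{\kappa U'}a)=\langle h_UF,h_{U'}F\rangle.
$$
As $\eta$ is invariant, the left hand side in the proposition is at most
$$
\Av_{U,U'}\Xi(g_{U'}g_U^{-1})\,\|F\|^2=\Xi(g_U)^2\|F\|^2,
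$$
by the product formula for spherical functions.
Finally, the Satake transform of this minuscule double coset \cite{Ma} gives
$$
\Xi(g_U)=\binom{2j}{j}\frac{N^{j^2/2}}{|\Gr|}\le4^jN^{-j^2/2}.\qedhere
$$
\end{proof}

\section{Points of large order}

For a prime $\ell\mid M$ let $z_\ell$ be the proportion of $a\in W^\times$ with $[a]\in\ell A$.
Recall that $\delta=j(j-4)/(2j+1)>0$.

\begin{proposition}\label{dens}
We have $z_\ell\ll(\log\ell)^{-\delta}$, uniformly in $k$.
\end{proposition}

\begin{proof}
We may assume that $\ell$ is large in terms of $j$.
Let $N$ be the largest power of $4$ with $N^{m+1}\le\log\ell$.
Then $N\ge16$ and $\ell>(N^m)!$.
Put $Z=\{a\in W^\times:[a]\in\ell A\}$, $z=z_\ell$ and $f={\bf 1}_Z-z$.
The function $f$ is invariant under $\om$ and $\tau$, and $\Av f^2=z(1-z)$.
As $[0]$ has order three, Theorem \ref{gen} gives $z<1$.

Fix $U_0\in\Gr$, and let $a\in W^\times$ be such that $g_{U_0}a\notin Z$.
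These $a$ have proportion $1-z$.
We claim that ${\bf 1}_{U_0}\in\mathbb R^V$ is not in the span of the ${\bf 1}_U$ with $g_Ua\in Z$.
Otherwise Cramer's rule would give an integral relation
$$
c_0{\bf 1}_{U_0}=\sum_{g_Ua\in Z}c_U{\bf 1}_U,\qquad 0<c_0\le|V|!<\ell.
$$
The same relation would then hold among the points $\sum_{v\in U}[a+v]$.
The points of $E(\Fb)$ whose order is not divisible by $\ell^{v_\ell(M)}$ form a subgroup, and this subgroup meets $A$ in $\ell A$.
By Proposition \ref{hecke}(c), it contains all points on the right hand side of the relation.
As $\ell\nmid c_0$, we would get $g_{U_0}a\in Z$. This proves the claim.

Let $\cal E$ be the space of all functions $U\mapsto\sum_{v\in U}\mu(v)$ on $\Gr$, where $\mu\in\mathbb R^V$.
Equip $\Gr$ with the uniform probability measure, and let $\Pi(U,U')$ be the kernel of the orthogonal projection onto $\cal E$.
This kernel is $\GL(V)$-invariant, so $|\Pi(U,U')|\le\Pi(U,U)=\dim{\cal E}\le N^m$.
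For any $a$, the number
$$
\Delta(a)=\Av_{U,U'}\,\Pi(U,U')^2f(g_Ua)f(g_{U'}a)
$$
is the squared Hilbert-Schmidt norm of the compression to $\cal E$ of multiplication by $U\mapsto f(g_Ua)$. In particular $\Delta(a)\ge0$.

If $g_{U_0}a\notin Z$, the claim gives a unit vector $\Psi\in\cal E$ which vanishes whenever $g_Ua\in Z$.
Then $\Av_Uf(g_Ua)\Psi(U)^2=-z$, and so $\Delta(a)\ge z^2$.
With Proposition \ref{mix} we conclude
$$
(1-z)z^2\ \le\ \Av_a\Delta(a)\ \le\ qN^{2m-j^2}z(1-z).
$$
Since $z<1$, we get $z\le qN^{-j(j-4)}\ll(\log\ell)^{-\delta}$.
\end{proof}

\begin{theorem}\label{order}
We have
$$
\Av_{a\in W^\times}\log|A/\langle[a]\rangle|\ \ll\ \frac n{(\log n)^\delta}.
$$
\end{theorem}

\begin{proof}
As $A$ is cyclic, the average is at most $\sum_{\ell\mid M}z_\ell\,v_\ell(M)\log\ell$.
Since $M$ is odd and divides $r^{3n}-1$, we have $v_\ell(M)\le v_\ell(r^{\ell-1}-1)+v_\ell(3n)$.
So the primes $\ell\le n^{1/3}$ contribute at most $n^{2/3}\log r+\log3n$.
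By Proposition \ref{dens}, the other primes contribute $\ll(\log n)^{-\delta}\log M$.
\end{proof}

\section{Class numbers}

\begin{theorem}[Weak Gauss conjecture]\label{main}
Let $q=16^j$ with $j\ge5$ odd, and let $\delta=j(j-4)/(2j+1)$.
There is a constant $C$ such that for every odd $k\ge3$ there is a real quadratic extension $K$ of $\F_q(t)$, of genus $g=2^k$ and discriminant $D=t^{2g+2}$, with
$$
h(K)\le|D|^{C/(\log\log|D|)^\delta},\qquad
R(K)\ge|D|^{\frac12-C/(\log\log|D|)^\delta}.
$$
In particular, as $K$ ranges over the real quadratic extensions of $\F_q(t)$,
$$
\liminf_{|D|\to\infty}\frac{\log h(K)}{\log|D|}=0,\qquad
\limsup_{|D|\to\infty}\frac{\log R(K)}{\log|D|}=\frac12.
$$
\end{theorem}

\begin{proof}
By Proposition \ref{field} and Theorem \ref{order}, the average of $\log h(K_a)$ over $a\in W^\times$ is $\ll g/(\log g)^\delta$.
So some $K_a$ satisfies the bound for $h$.
The bound for $R$ follows from $h(K_a)R(K_a)\ge q^g$.
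\end{proof}

The same average shows that $h(K_a)=|D|^{o(1)}$ for all but a proportion $o(1)$ of the parameters $a$.
We end with a criterion for bounded class numbers.

\begin{corollary}\label{bounded}
There is a constant $c>0$, depending only on $q$, with the following property.
If $k$ is a sufficiently large prime and
$$
\sum_{\ell\mid M,\ \ell\nmid q+r+1}(\log\ell)^{-\delta}<c,
$$
then some real quadratic extension of $\F_q(t)$ of genus $2^k$ has class number at most $(q+r+1)^2$.
\end{corollary}

\begin{proof}
By Proposition \ref{dens}, for small $c$ there is an $a\in W^\times$ such that no prime in the sum divides $|A/\langle[a]\rangle|$.
The prime factors of $n$ exceed $k$. So for large $k$, a prime $\ell\mid q+r+1$ does not divide $n$.
For such $\ell$ we have $v_\ell(r^{3n}-1)=v_\ell(r^3-1)$, and therefore $v_\ell(M)\le v_\ell(q+r+1)$.
Thus $|A/\langle[a]\rangle|$ divides $q+r+1$, and Proposition \ref{field} gives the claim.
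\end{proof}

We do not know how to verify this hypothesis for infinitely many $k$.

\begin{thebibliography}{GaHS}
\small
\bibitem[CH]{CH} D. Ciubotaru, M. Harris, \emph{On the generalized Ramanujan conjecture over function fields}, arXiv:2204.06053.
\bibitem[DK]{DK} A. Deitmar, M.-H. Kang, \emph{Tree-lattice zeta functions and class numbers}, arXiv:1402.4759.
\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[Di]{Di} Y. Diao, \emph{On the average of class numbers of indefinite binary quadratic forms}, arXiv:2610.28001.
\bibitem[GHS]{GHS} W. T. Gan, M. Harris, W. Sawin, \emph{Local parameters of supercuspidal representations}, arXiv:2109.07737.
\bibitem[GaHS]{GaHS} P. Gaudry, F. Hess, N. Smart, \emph{Constructive and destructive facets of Weil descent on elliptic curves}, J. Cryptology 15 (2002).
\bibitem[GV]{GV} G. van der Geer, M. van der Vlugt, \emph{Reed-Muller codes and supersingular curves I}, Compositio Math. 84 (1992).
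\bibitem[GL]{GL} A. Genestier, V. Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.
\bibitem[Ho]{Ho} C. Hooley, \emph{On the Pellian equation and the class number of indefinite binary quadratic forms}, J. Reine Angew. Math. 353 (1984).
\bibitem[Ih]{Ih} Y. Ihara, \emph{On modular curves over finite fields}, in: Discrete subgroups of Lie groups and applications to moduli (Bombay, 1973), Oxford Univ. Press, 1975.
\bibitem[LV]{LV} G. Lachaud, S. Vl\u adu\c t, \emph{Gauss problem for function fields}, J. Number Theory 85 (2000).
\bibitem[LL]{LL} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[VL]{VL} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).
\bibitem[Ma]{Ma} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford Univ. Press, 1995, Chapter V.
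\bibitem[PPW]{PPW} R. Patterson, A. van der Poorten, H. Williams, \emph{Sequences of Jacobian varieties with torsion divisors of quadratic order}, Funct. Approx. Comment. Math. 39 (2008).
\bibitem[Pr]{Pr} G. Prasad, \emph{Strong approximation for semi-simple groups over function fields}, Ann. of Math. 105 (1977).
\bibitem[Sa]{Sa} P. Sarnak, \emph{Class numbers of indefinite binary quadratic forms}, J. Number Theory 15 (1982).
\bibitem[Sc]{Sc} T. A. Schmidt, \emph{Infinitely many real quadratic fields of class number one}, J. Number Theory 54 (1995).
\bibitem[Ta]{Ta} M. Tadi\'c, \emph{Spherical unitary dual of general linear group over non-Archimedean local field}, Ann. Inst. Fourier 36 (1986).
\bibitem[Ya]{Ya} Y. Yamamoto, \emph{Real quadratic number fields with large fundamental units}, Osaka J. Math. 8 (1971).
\end{thebibliography}

\end{document}
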